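\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{times,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\bfk{\mathbf{k}}
\def\P{\mathbb{P}}
\def\bbA{\mathbb{A}}
\def\GL{\mathsf{GL}}
\def\PGL{\mathsf{PGL}}
\def\Bir{\mathsf{Bir}}
\def\X{\mathcal{X}}
\def\cZ{\mathcal{Z}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\fa{\mathfrak{a}}
\def\fq{\mathfrak{q}}
\def\ft{\mathfrak{t}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
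\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ini}{in}
\newcommand{\sect}[1]{\par\medskip\noindent{\bf #1. --}\ }
\newcommand{\step}[1]{\par\smallskip\noindent{\bf Step #1.--}\ }

\begin{document}

\title[]{Birational conjugacies between endomorphisms of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\sect{1. The statements}
Fix an algebraically closed field $\bfk$ of characteristic $0$. An endomorphism $f$ of $\P^n_\bfk$ has degree $d$ when it is defined by $n+1$ forms of degree $d$ with no common zero. A general point then has $d^n$ preimages, so $d$ is invariant under birational conjugacy. Cantat and Xie \cite{CX} showed that birationally conjugate endomorphisms of $\P^2_\bfk$ of degree $\geq 2$ are linearly conjugate, which settled a question of Gauthier and Vigny for the plane. We determine what happens in every dimension. Call an irreducible hypersurface $H$ {\bf totally periodic} if $f^{-N}(H)=H$ for some $N\geq 1$.

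\begin{thmA}
Let $f_1$ be an endomorphism of $\P^n_\bfk$ of degree $d\geq 2$. There are homogeneous coordinates $[X_0:\dots:X_n]$ and an integer $r\geq -1$ such that the totally periodic hypersurfaces of $f_1$ are the hyperplanes $\{X_i=0\}$, $0\leq i\leq r$, and such that the following holds for every $h\in\Bir(\P^n_\bfk)$ that conjugates $f_1$ to an endomorphism.
\begin{enumerate}
\item If $r\leq 0$, then $h$ is an automorphism.
\item If $r\geq 1$, then $h=g\circ h_0$, where $g\in\PGL_{n+1}(\bfk)$ and $h_0$ is monomial. In the coordinates $(x,y)\in\bbA^r\times\bbA^{n-r}$ of the chart $X_0=1$,
\[
h_0(x,y)=(x^{p_1},\dots,x^{p_r},\,x^{q_1}y_1,\dots,x^{q_{n-r}}y_{n-r})
\]
for some basis $(p_i)$ of $\Z^r$ and some $q_j\in\Z^r$.
\end{enumerate}
\end{thmA}

For $n\geq 3$, one cannot in general replace $h$ by an automorphism.

\begin{eg}\label{eg}
Let $n\geq 3$ and $d\geq 2$. The map $h(x,y)=(x,xy_1,y_2,\dots,y_{n-1})$ conjugates $f_1$ to $f_2$, where
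\begin{align*}
f_1(x,y)&=(x^d,\ y_1^d+1,\ y_2^d+1,\dots,y_{n-1}^d+1),\\
f_2(x,y)&=(x^d,\ y_1^d+x^d,\ y_2^d+1,\dots,y_{n-1}^d+1).
\end{align*}
Both extend to endomorphisms of $\P^n_\bfk$ whose critical locus is the union of the coordinate hyperplanes. The critical hyperplanes that are not invariant are the $\{y_j=0\}$. These $n-1$ hyperplanes and their images have a common point for $f_1$, and none for $f_2$. So $f_1$ and $f_2$ are not linearly conjugate. Here $r=1$, so the bound in Assertion (1) is optimal.
\end{eg}

Let $\kappa(n,d)$ be the supremum of the number of linear conjugacy classes of endomorphisms of $\P^n_\bfk$ of degree $d$ in a single birational conjugacy class. The theorem of \cite{CX} says that $\kappa(2,d)=1$.

\begin{thmB}
For every $n\geq 3$ there are constants $c_n,C_n>0$ such that, for all $d\geq 2$,
\[
\max\{2,\;c_n\,d^{(n-1)^2}\}\leq \kappa(n,d)\leq C_n\,d^{(n-1)^2}.
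\]
\end{thmB}

Both theorems come from a statement on valuations. Let $\nu$ be a divisorial valuation of $\bfk(\P^n)$, and set $f_*\nu(\varphi)=\nu(\varphi\circ f)$. We say that $\nu$ is {\bf totally periodic} if, for some $N\geq1$, the valuations $\nu'$ with $f^N_*\nu'$ proportional to $\nu$ are exactly the multiples of $\nu$. For a form $Q$, put $\nu(Q)=\nu(Q/\ell^{\deg Q})$, where $\ell$ is a linear form that does not vanish on the center of $\nu$. We say that $\nu$ is {\bf monomial} in the coordinates $X_i$ if $\nu(Q)$ is always the minimum of $\nu$ on the monomials of $Q$.

\begin{thmC}
For every endomorphism $f$ of $\P^n_\bfk$ of degree $\geq 2$, there is a system of homogeneous coordinates in which all totally periodic divisorial valuations are monomial.
\end{thmC}

\begin{corD}
Let $h\colon\P^n_\bfk\dashrightarrow Y$ be a dominant rational map to a projective variety, with $h\circ f=f_Y\circ h$ for some endomorphism $f_Y$ of $Y$. In the coordinates of Theorem~C, $h$ is a monomial map to a normal projective toric variety, followed by a finite morphism. In particular, every normal projective birational model of $\P^n_\bfk$ on which $f$ is regular is toric.
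\end{corD}

Theorem~C is proved in Sections~2 to 7, and Corollary~D and Theorem~A follow in Section~7. The two bounds of Theorem~B are obtained in Sections~8 and 10, and Section~9 deals with centralizers. Theorem~A fails in positive characteristic, by \cite[\S 8]{CX}. For $d=1$, see \cite{Blanc}.

The linearity of totally invariant subvarieties of $\P^n$ was recently established in \cite{LM}, and Matsuzawa and Yoshikawa \cite{MY} showed that they are coordinate subspaces for a common system of coordinates. This gives the description of the totally periodic hypersurfaces in Theorem~A, which we recover by a different method. It does not determine $h$, which could a priori be any automorphism of $\mathbb{G}_m^r\times\bbA^{n-r}$. For $n=2$, that difficulty is handled in \cite{CX} with the valuative tree of Favre and Jonsson \cite{FJ}; we use the normalized volume of Li \cite{Li} instead. Corollary~D extends the classification of invariant pencils of plane curves by Dabija and Jonsson \cite{DJ}. Our use of the trace as a substitute for a Frobenius splitting is in the spirit of Kawakami and Totaro \cite{KT}. Eigenvaluations also appear in the work of Luo and Meng \cite{LM2} and of Yoshikawa \cite{Yo} on log Calabi--Yau structures.

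\sect{2. Valuations on the cone}
Until the end of Section~6, $\bfk=\C$. Set $V=\C^{n+1}$ and $S=\C[X_0,\dots,X_n]=\bigoplus S_m$. Let $F=(F_0,\dots,F_n)\colon V\to V$ be a homogeneous lift of $f$, of degree $d\geq 2$. It is finite and flat, of topological degree $\delta=d^{n+1}$. We denote by $J_N$ the Jacobian determinant of $F^N$, and set $J=J_1$.

In these sections, valuations are real valuations of $\C(V)$, trivial on $\C$ and centered at the origin. We write $u\geq v$ if $u(Q)\geq v(Q)$ for all $Q\in S$. We denote by $A(u)$ the log discrepancy of $u$ (see \cite{JM}), and set
\[
\gr_uS=\bigoplus_\lambda\{u\geq\lambda\}/\{u>\lambda\},\qquad
\vol(u)=\limsup_{\lambda\to\infty}\frac{\dim S/\{u\geq\lambda\}}{\lambda^{n+1}/(n+1)!}.
\]
A valuation $u$ is {\bf homogeneous} if the ideals $\{u\geq\lambda\}$ are. In that case, if the classes of some forms $Q_1,\dots,Q_s$ generate $\gr_uS$, then
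\begin{equation}\label{eq:gen}
\text{each $Q\in S$ is a combination of monomials in the $Q_i$ of valuation $\geq u(Q)$.}
\end{equation}
Given linear coordinates and $a\in\R_{>0}^{n+1}$, the {\bf monomial} valuation $w_a$ is defined by $w_a(\sum c_\alpha X^\alpha)=\min\{\langle a,\alpha\rangle\,;\,c_\alpha\neq0\}$. One has $A(w_a)=\sum a_i$. A homogeneous valuation is monomial in some coordinates if and only if $\gr_uS$ is generated in degree one. It is then monomial in every basis of $S_1$ that splits the induced filtration of $S_1$.

Set $F_\bullet u(Q)=\frac1d\,u(Q\circ F)$. Since $F$ is finite and $F^{-1}(0)=\{0\}$, the map $F_\bullet$ is onto. Moreover $u$ is quasi-monomial (that is, Abhyankar) if and only if $F_\bullet u$ is, and then
\begin{equation}\label{eq:ram}
d\,A(F_\bullet u)=A(u)+u(J).
\end{equation}
For divisorial valuations this is the ramification formula \cite[proof of 5.20]{KM}; it extends by continuity along cones of quasi-monomial valuations.

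We say that $v$ is {\bf totally invariant} if $F_\bullet^{-1}(v)=\{v\}$. Suppose this is the case, and let $Q\in S$. Its characteristic polynomial over $F^*S$ gives a relation
\begin{equation}\label{eq:char}
Q^\delta+\sum_{j=1}^{\delta}(s_j\circ F)\,Q^{\delta-j}=0,\qquad s_j\in S,\quad d\,v(s_j)\geq j\,v(Q).
\end{equation}
The inequalities hold because all conjugates of $Q$ have valuation $v(Q)$, for any extension of $v$ to a Galois closure. If $v$ is also quasi-monomial, \eqref{eq:ram} gives $v(J_N)=(d^N-1)A(v)$.

\begin{lem}\label{lem:basic}
Let $v$ be a totally invariant divisorial valuation, and $u$ a valuation.
\begin{enumerate}
\item If $F_\bullet u\geq v$, then $u\geq v$.
\item If $u$ is quasi-monomial and $u\geq v$, then $A(u)\geq A(v)$.
\item $\vol(u)\leq\vol(F_\bullet u)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) In \eqref{eq:char} we have $u(s_j\circ F)\geq jv(Q)$. If $u(Q)<v(Q)$, the term $Q^\delta$ would have smaller valuation than all the others.

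(2) Choose $u_N$ with $F_\bullet^Nu_N=u$. Then $u_N\geq v$ by (1), so $d^NA(u)\geq u_N(J_N)\geq(d^N-1)A(v)$. Let $N$ go to infinity.

(3) The ideal $\{u\geq d\lambda\}$ contains the ideal generated by $F^*\{F_\bullet u\geq\lambda\}$. By flatness, its colength is at most $d^{n+1}$ times that of $\{F_\bullet u\geq\lambda\}$. (This inequality is also used in \cite{LM2}.)
\end{proof}

\begin{lem}\label{lem:fg}
Let $v=\ord_E$ be totally invariant, and set $\fa_m=\{v\geq m\}\subset S$. The algebras $\bigoplus_{m\geq0}\fa_m$ and $\gr_vS$ are finitely generated.
\end{lem}

\begin{proof}
For a valuation $u$, the number $u(\fa_\bullet)=\inf_m u(\fa_m)/m$ is the largest $c$ such that $u\geq cv$. By Lemma~\ref{lem:basic}, every quasi-monomial $u$ satisfies
\begin{equation}\label{eq:lc}
A(u)\geq A(v)\,u(\fa_\bullet),
\end{equation}
with equality for $u=v$. Valuations with another center vanish on $\fa_\bullet$. The valuative formula for the log canonical threshold of a graded sequence \cite[\S2]{JM} therefore gives $m\lct(\fa_m)\to A(v)$.

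Choose $m$ and a rational number $0<c<\lct(\fa_m)$ with $cm>A(v)-1$. The pair $(V,\fa_m^c)$ is klt, and $E$ has log discrepancy $<1$ for it. By \cite[Corollary 1.4.3]{BCHM}, there is a projective birational morphism $Y\to V$, with $Y$ $\Q$-factorial, whose only exceptional divisor is $E$. As $V$ is smooth, $-E$ is relatively ample. So $\bigoplus\fa_m=\bigoplus H^0(Y,-mE)$ is finitely generated, and so is its quotient $\gr_vS$.
\end{proof}

\sect{3. A klt degeneration}
Let $(V,\Delta)$ be a klt pair, with $\Delta$ an effective $\Q$-divisor. A {\bf Koll\'ar component} is a prime divisor $E=\pi^{-1}(0)$, where $\pi\colon Y\to V$ is projective and an isomorphism over $V\setminus\{0\}$, $-E$ is $\Q$-Cartier and $\pi$-ample, and $(Y,E+\Delta_Y)$ is plt. Here $\Delta_Y$ is the strict transform of $\Delta$. We use the following two theorems.

\smallskip
\noindent{\it Stable degeneration.} The normalized volume $(A(u)-u(\Delta))^{n+1}\vol(u)$ has a minimizer \cite{Blum}, which is unique up to scaling \cite{XZ1} and quasi-monomial \cite{Xu}. This minimizer $u$ is a pointwise limit of multiples of Koll\'ar components \cite{LX2}. The algebra $\gr_uS$ is finitely generated, and $\Spec(\gr_uS)$ is klt for a suitable boundary \cite{XZ2,LX1}.

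\smallskip
\noindent{\it The ACC for log canonical thresholds} \cite{HMX}. Given a dimension and a finite set of coefficients, there is $\epsilon>0$ with the following property. If $E$ is reduced, $D$ is an effective $\Q$-Cartier divisor with coefficients in that set, and $(Y,E+(1-\epsilon)D)$ is log canonical, then $(Y,E+D)$ is log canonical.

\begin{pro}\label{pro:klt}
Let $v$ be a homogeneous, totally invariant, divisorial valuation. There is a homogeneous, totally invariant valuation $u\geq v$ such that $A(u)=A(v)$, $\gr_uS$ is finitely generated, and $\Spec(\gr_uS)$ is klt for some boundary.
\end{pro}

\begin{proof}
We may assume that $v$ has value group $\Z$. Let $\cL$ be the set of quasi-monomial valuations $u\geq v$ with $A(u)=A(v)$. By Lemma~\ref{lem:fg}, there is $m$ such that $\fa_{jm}=\fa_m^j$ for all $j\geq1$. Set $c=A(v)/m$. By \eqref{eq:lc}, the pair $(V,\fa_m^c)$ is log canonical, and its log canonical places are the multiples of the elements of $\cL$.

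Let $\Delta=\frac{c}{p}(D_1+\dots+D_p)$, where $p>c$ and the $D_i$ are defined by general combinations of generators of $\fa_m$. By Bertini's theorem on a log resolution of $\fa_m$, the pair $(V,\Delta)$ is log canonical, with the same log canonical places. Choose a rational $\epsilon\in(0,1)$ as in the ACC, for dimension $n+1$ and the coefficients of $\Delta$. The pair $(V,(1-\epsilon)\Delta)$ is klt. Let $u$ minimize its normalized volume.

Let $E\subset Y$ be a Koll\'ar component of this pair. By the choice of $\epsilon$, $(Y,E+\Delta_Y)$ is log canonical. We have
\[
K_Y+E+\Delta_Y=\pi^*(K_V+\Delta)+\alpha E,
\]
where $\alpha\geq0$ is the log discrepancy of $E$ for $(V,\Delta)$. So the log discrepancy of $v$ for $(Y,E+\Delta_Y)$ is $-\alpha\,v(E)$. Since $v(E)>0$, we get $\alpha=0$.

Now $A$ is lower semicontinuous \cite{JM} and $u$ is a limit of multiples of such $\ord_E$. Hence $A(u)\leq u(\Delta)$, and after scaling $u\in\cL$. On $\cL$ the normalized volume equals $(\epsilon A(v))^{n+1}\vol$. Thus $u$ is the unique minimizer of $\vol$ on $\cL$. The homotheties of $V$ preserve $\cL$ and $\vol$, so $u$ is homogeneous.

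Finally, suppose $F_\bullet u'=u$. Then $u'\geq v$ by Lemma~\ref{lem:basic}(1), and
\[
A(u')=dA(u)-u'(J)\leq dA(v)-v(J)=A(v).
\]
By Lemma~\ref{lem:basic}(2) and (3), $u'\in\cL$ and $\vol(u')\leq\vol(u)$. So $u'=u$.
\end{proof}

\sect{4. Lifting the grading}
By a theorem of Braun \cite{Braun}, the smooth locus of a small neighborhood of a klt point $x$ has finite fundamental group. Together with the purity of the branch locus, this has the following consequence: {\it the finite covers of the germ at $x$ by normal irreducible germs that are \'etale in codimension one have bounded degree.}

\begin{pro}\label{pro:mono}
Let $u$ be a homogeneous, totally invariant valuation. If $B=\gr_uS$ is finitely generated and $\Spec B$ is klt for some boundary, then $u$ is monomial in some linear coordinates.
\end{pro}

\begin{proof}
We shall show that the grading of $B$ comes from a linear vector field on $V$.

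\step{1} {\it Reduction to integer values} (compare \cite{LX1}). Let $Q_1,\dots,Q_s$ be forms whose classes generate $B$, and set $b_i=u(Q_i)$. Let $I$ be the ideal of relations between the $Q_i$. By \eqref{eq:gen}, $B=\C[T_1,\dots,T_s]/\ini_b(I)$, where $\ini_b$ takes the part of lowest weight. Let $s_{ij}$ be the coefficients attached to $Q_i$ in \eqref{eq:char}. Then
\begin{equation}\label{eq:ineq}
u(Q_i\circ F)\geq db_i,\qquad d\,u(s_{ij})\geq jb_i.
\end{equation}
Once $Q_i\circ F$ and $s_{ij}$ are expanded as in \eqref{eq:gen}, these follow from finitely many homogeneous rational linear inequalities satisfied by $b$.

Choose a rational vector $b'$ close to $b$ in the smallest rational subspace containing $b$. It satisfies the same inequalities, and $\ini_{b'}(I)=\ini_b(I)$ because the Gr\"obner fan of $I$ is rational. The weights $b'$ thus define a filtration of $S$ whose graded ring is the domain $B$. This filtration is a valuation satisfying \eqref{eq:ineq}. Our goal is to show that $B$ is generated in degree one, and we shall use total invariance only through \eqref{eq:ineq}. So we may assume that $u$ takes integer values.

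\step{2} {\it The degeneration.} Set
\[
R=\bigoplus_{\lambda\in\Z}\{u\geq\lambda\}\,t^{-\lambda}=\C[t,Q_1t^{-b_1},\dots,Q_st^{-b_s}]\subset S[t^{\pm1}].
\]
This ring is bigraded, by the degree in $S$ and the degree in $t$. We have $R[1/t]=S[t^{\pm1}]$ and $R/tR=B$. So $\X=\Spec R$ and its divisor $\X_0=\{t=0\}=\Spec B$ are normal varieties. By \eqref{eq:char} and \eqref{eq:ineq}, the map $(x,t)\mapsto(F(x),t^d)$ extends to a finite surjective endomorphism $\Phi$ of $\X$. It is ramified to order $d$ along $\X_0$.

Set $\tilde J=Jt^{-u(J)}\in R\setminus tR$ and $\tilde J_N=\prod_{j<N}\tilde J\circ\Phi^j$. The ramification divisor of $\Phi^N$ is the divisor of $t^{d^N-1}\tilde J_N$. Let $\Tr_N$ be the trace of $\Phi^N$ on rational functions, so that $\Tr_N((g\circ\Phi^N)\,g')=g\Tr_N(g')$. By Dedekind's theorem on the different and the normality of $R$,
\[
\Tr_N\big(g/(t^{d^N-1}\tilde J_N)\big)\in R\quad\text{for all }g\in R.
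\]
Consequently, if $\theta$ is a derivation of $R$, then so is
\[
\theta'(g)=\Tr_N\left(\frac{\theta(g\circ\Phi^N)}{t^{d^N-1}\tilde J_N}\right),
\]
and $\theta'(t)=d^N\Tr_N(\theta(t)/\tilde J_N)$. So the bigraded ideal $\fq=\{\theta(t)\,;\,\theta\in\mathrm{Der}_\C(R)\}$ satisfies
\begin{equation}\label{eq:q}
\Tr_N(\fq/\tilde J_N)\subset\fq\quad\text{for all }N\geq1.
\end{equation}

\step{3} {\it The ideal $\fq$ is equal to $R$.} Suppose that its zero set $Z$ is not empty. It lies in the locus where $t\colon\X\to\bbA^1$ is not smooth, that is, in the singular locus of $\X_0$. By \eqref{eq:q}, $\Tr_1(\fq)\subset\fq$. Also $\tilde J_N\notin\fq$ for all $N$, since $\Tr_N(1)$ is a non-zero constant.

The value of $\Tr_1(g)$ at $x$ is the sum of the values of $g$ on $\Phi^{-1}(x)$, weighted by the local degrees. If $x\in Z$ had a preimage $y\notin Z$, some $g\in\fq$ would vanish at all preimages of $x$ except $y$, and $\Tr_1(g)$ would not vanish at $x$. Thus $\Phi^{-1}(Z)\subset Z$. The decreasing sequence $\Phi^{-N}(Z)$ is stationary and $\Phi$ is onto, so $\Phi^{-1}(Z)=Z$. After replacing $\Phi$ by an iterate, each component of $Z$ is mapped onto itself.

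If $\tilde J$ vanished on $Z$, so would every $\tilde J\circ\Phi^j$, and $\tilde J_N$ would lie in $\fq$ for large $N$. So there is a component $Z_0$ of $Z$ on which $\tilde J$, and hence each $\tilde J_N$, is not identically zero. Its dimension $e$ is at most $n$. The coordinate rings of $Z_0$ and $\X_0$ are graded, and $\Phi^*$ multiplies degrees by $d$. Comparing Hilbert series, we see that $\Phi$ has degree $d^e$ on $Z_0$ and $d^{n+1}$ on $\X_0$.

Let $x$ be a very general point of $Z_0$. For every $N$, it has $d^{Ne}$ preimages under $\Phi^N$, all in $Z_0\setminus\{\tilde J_N=0\}$. At one of them, the local degree of $\Phi^N|_{\X_0}$ is at least $d^N$.

On the other hand, $\Phi^N|_{\X_0}$ is \'etale in codimension one on $\{\tilde J_N\neq0\}$. Indeed, suppose that $\tilde J_N(y)\neq0$ and that $\X_0$ is smooth at $y$ and at $\Phi^N(y)$. In local coordinates, $\Phi^N(t,z)=(t^{d^N},G(t,z))$, and the formula for the ramification divisor shows that $\det\partial_zG$ is a unit. For large $N$, this contradicts Braun's theorem at $x$.

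\step{4} {\it Conclusion.} There is now a derivation $\theta$ of $R$ with $\theta(t)=1$, and we may take it of bidegree $(0,-1)$. The derivation $\xi=t\theta-t\partial_t$ of $S[t^{\pm1}]$ has bidegree $(0,0)$ and kills $t$, so it is a linear vector field on $V$. If $u(Q)=\lambda$, then
\[
(\xi Q-\lambda Q)\,t^{-\lambda}=t\,\theta(Qt^{-\lambda})\in tR,
\]
which means that $u(\xi Q-\lambda Q)>\lambda$. Hence $\xi$ is diagonalizable on each $S_m$, and $\{u\geq\lambda\}$ is the sum of its eigenspaces with eigenvalue $\geq\lambda$. So $u$ is monomial in a basis of $S_1$ made of eigenvectors of $\xi$.
\end{proof}

\sect{5. Adapted coordinates}
Say that a monomial valuation $w_a$ is {\bf admissible} for $F$ if $w_a(F_i)\geq da_i$ for all $i$. A totally invariant monomial valuation is admissible. If $w_a$ is admissible and $s^a$ denotes the diagonal matrix with entries $s^{a_i}$, the limit
\[
\bar F(x)=\lim_{s\to0^+}s^{-da}F(s^ax)
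\]
exists; $\bar F_i$ is the part of $F_i$ of weight $da_i$. The resultant of $s^{-da}F(s^ax)$ does not depend on $s$, so $\bar F^{-1}(0)=\{0\}$. In particular $\bar F$ is dominant, and its Jacobian $\bar J$ is not zero. Writing $\ini_a$ for the part of lowest weight, we obtain
\begin{equation}\label{eq:initial}
\ini_a(Q\circ F)=\ini_a(Q)\circ\bar F,\qquad \ini_a(J)=\bar J,\qquad w_a(J)=(d-1)\textstyle\sum a_i.
\end{equation}

Let $\cZ$ be the set of linear subspaces $Z\subset V$ such that some iterate $G$ of $F$ satisfies $G^{-1}(Z)=Z$ and $G^*I_Z\subset I_Z^2$, where $I_Z$ is the ideal of $Z$. This set is stable under intersection, and does not change if $F$ is replaced by an iterate.

\begin{lem}\label{lem:flag}
If $w_a$ is admissible for an iterate of $F$, in some linear coordinates, then every subspace $V_{\leq\lambda}=\{X_i=0\text{ for all $i$ with }a_i>\lambda\}$, $\lambda\geq0$, belongs to $\cZ$.
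\end{lem}

\begin{proof}
We may assume that the iterate is $F$. Let $x\neq0$, let $\mu$ be the largest weight of a non-zero coordinate of $x$, and let $x'$ be the component of $x$ of weight $\mu$. By admissibility, $F_i(x)=0$ if $a_i>\mu$, and $F_i(x)=\bar F_i(x')$ if $a_i=\mu$. The vector $\bar F(x')$ is non-zero and of weight $\mu$. So $F(x)$ has the same largest weight as $x$, and $F^{-1}(V_{\leq\lambda})=V_{\leq\lambda}$.

If $a_i>\lambda$, each monomial of $X_i\circ F^N$ has degree $d^N$ and weight $\geq d^Na_i$. It therefore has at least $d^N(a_i-\lambda)/\max_ja_j$ factors of weight $>\lambda$, and this number exceeds $2$ for large $N$.
\end{proof}

The next lemma is a special case of the main theorem of \cite{MY}. We include a short proof.

\begin{lem}\label{lem:coord}
The set $\cZ$ is finite, and there are linear coordinates in which all its elements are coordinate subspaces.
\end{lem}

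\begin{proof}
It suffices to find such coordinates for each finite subfamily that contains $V$ and is stable under intersection, since this bounds the size of $\cZ$ by $2^{n+1}$. Fix such a family and an iterate $G$ that works for all its members. For each member $Z$, choose a complement $Z^\circ$ in $Z$ of the sum of the members $Z'\subsetneq Z$. Then $Z=\sum_{Z'\subset Z}Z'^\circ$, and we only need to show that the sum of all the $Z^\circ$ is direct.

Suppose $\sum z_Z=0$ with $z_Z\in Z^\circ$, and let $Z$ be maximal with $z_Z\neq0$. Let $\ell$ be a linear form on $Z$ that vanishes on all members $Z'\subsetneq Z$, but not at $z_Z$. Let $W$ be the union of the members that do not contain $Z$. For each of these members $Z'$, the function $\ell\circ G^N$ on $Z$ lies in $I_{Z\cap Z'}^{2^N}$. Every associated prime of the ideal $I_W|_Z$ contains one of the $I_{Z\cap Z'}$. By primary decomposition, $\ell\circ G^N$ is thus, for large $N$, the restriction to $Z$ of a form $Q$ of the same degree that vanishes on $W$.

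The average of $Q$ over the fibers of $G^N$, counted with multiplicities, is a linear form on $V$. It equals $\ell$ on $Z$ and $0$ on $W$, because both sets are totally invariant. Applying it to $\sum z_Z=0$ gives $\ell(z_Z)=0$, a contradiction.
\end{proof}

We call such coordinates {\bf adapted}. By Lemma~\ref{lem:flag}, {\it a monomial valuation that is admissible for an iterate of $F$ is monomial in adapted coordinates.}

\sect{6. A torus of symmetries}
Propositions~\ref{pro:klt} and~\ref{pro:mono} provide a monomial valuation above $v$ with the same log discrepancy. The following lemma will allow us to move it until it equals $v$.

\begin{lem}\label{lem:torus}
Let $G\colon V\to V$ be a homogeneous polynomial map of degree $d\geq2$ with $G^{-1}(0)=\{0\}$. Let $C\subset S$ be a graded subalgebra of transcendence degree $\leq n$ that contains the Jacobian of $G$ and satisfies $G^*C\subset C$. Let $T$ be the identity component of the subgroup of $\GL(V)$ that fixes $C$ pointwise, and $\ft$ its Lie algebra.

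Then $T$ is a torus of positive dimension. Moreover, there is a linear automorphism $L$ of $\ft$ such that $L/d$ has finite order and
\begin{equation}\label{eq:equiv}
G(e^{\zeta}x)=e^{L\zeta}G(x)\qquad(\zeta\in\ft,\ x\in V).
\end{equation}
\end{lem}

\begin{proof}
Let $M\subset S^{n+1}$ be the graded module of polynomial vector fields that kill $C$; it is not zero. Let $M'\subset S^{n+1}$ be the submodule generated by the $\theta\circ G$, $\theta\in M$. Since $G$ is flat, $M'\simeq M\otimes_{S,G^*}S$, and $M'$ is the set of $\psi$ such that $\sum_i\psi_i\cdot(\partial_ic)\circ G=0$ for all $c\in C$. By the chain rule, $\theta\mapsto DG\cdot\theta$ is an injective homomorphism $M\to M'$.

This homomorphism is onto. Indeed, let $\psi\in M'$. The rational vector field $\theta=DG^{-1}\psi$ kills $G^*C$, hence also $C$, which is algebraic over $G^*C$. Suppose that $\theta$ has a pole of order $e\geq1$ along a prime divisor $H=\{P=0\}$. Then $P$ divides the Jacobian of $G$. The field $P^e\theta$ is regular and non-zero at the generic point of $H$. It kills the Jacobian, so it is tangent to $H$. But $DG\cdot P^e\theta=P^e\psi$ vanishes on $H$. This is impossible, because the finite map $G|_H$ is generically an immersion.

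Let $j_1,\dots,j_p$ be the degrees of the minimal generators of $M$. Those of $M'$ are the $dj_i$, and by the isomorphism they are also the $j_i+d-1$. So the finite set $\{j_i-1\}$ is invariant under multiplication by $d$, and all the $j_i$ are equal to $1$. Thus $M$ is generated by its linear part $\ft$, and $\ft\neq0$. The isomorphism in lowest degree gives an automorphism $L$ of $\ft$ with $DG(x)\,\zeta x=(L\zeta)\,G(x)$. Integrating, we get \eqref{eq:equiv}.

As $G$ is onto and $\|G(x)\|\asymp\|x\|^d$, it follows that $\|e^{sL\zeta}\|\asymp\|e^{s\zeta}\|^d$ for $s\in\C$. If $\zeta\in\ft$ were nilpotent and non-zero, the $L^N\zeta$ would be nilpotent of unbounded order. So $T$ has no non-trivial unipotent element, and it is a torus. By \eqref{eq:equiv}, $L$ maps the lattice $\{\zeta\,;\,e^{2\pi i\zeta}=1\}$ into itself. On the real span $\ft_\R$ of this lattice, the spectral radius is a norm whose unit ball is a polytope. The growth estimate shows that $L/d$ preserves this norm, so it has finite order.
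\end{proof}

\begin{thm}\label{thm:cone}
Every homogeneous divisorial valuation $v$ that is totally invariant under an iterate of $F$ is monomial in adapted coordinates.
\end{thm}

\begin{proof}
Replace $F$ by an iterate, so that $v$ is totally invariant and $F(Z)=Z$ for every $Z\in\cZ$. In adapted coordinates, set
\[
\cP=\Big\{a\in\R_{>0}^{n+1}\,;\ w_a\text{ is admissible for }F,\ \ w_a\geq v,\ \ \sum a_i=A(v)\Big\}.
\]
The functions $a\mapsto w_a(Q)$ are concave and continuous, and $a_i\geq v(X_i)>0$ on $\cP$. So $\cP$ is compact and convex. It is not empty, by Propositions~\ref{pro:klt} and~\ref{pro:mono}. Let $a$ be an extreme point of $\cP$. We assume that $w_a\neq v$ and derive a contradiction.

\step{1} The inequality $w_a\geq v$ gives a homomorphism $\gr_vS\to\gr_{w_a}S=S$. It sends the class of $Q$ to $\ini_a(Q)$ if $w_a(Q)=v(Q)$, and to $0$ otherwise. By assumption it is not injective. As $\gr_vS$ is a finitely generated domain of dimension $n+1$, the image $C$ has transcendence degree $\leq n$. By \eqref{eq:initial}, $\bar F^*C\subset C$. Also $\bar J\in C$, since $w_a(J)=(d-1)A(v)=v(J)$.

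Lemma~\ref{lem:torus}, applied to $\bar F$ and $C$, gives $T$ and $L$. Set $\alpha=\mathrm{diag}(a)$. The algebra $C$ is graded by the weight, so the connected group $\{e^{s\alpha}\}$ normalizes the torus $T$, and therefore commutes with it. Fix a non-zero $\zeta\in\ft_\R$.

\step{2} {\it The matrix $\zeta$ is diagonal, and $L\zeta=d\zeta$.} Choose $N$ with $L^N=d^N$, and a basis of common eigenvectors of $\alpha$ and $\zeta$. In this basis, the $i$-th component of $\bar F^N$ is homogeneous for $\zeta$, of weight $d^N$ times the $i$-th eigenvalue. The other monomials of $X_i\circ F^N$ have larger $\alpha$-weight. So, for small $\epsilon>0$, the eigenvalues of $\alpha\pm\epsilon\zeta$ define two monomial valuations that are admissible for $F^N$. By Lemma~\ref{lem:flag}, their flags $V^\pm_{\leq\lambda}$ consist of elements of $\cZ$. These are coordinate subspaces for the adapted coordinates. They are invariant under $F$, hence under $\bar F$.

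The eigenspaces $V_\lambda$ of $\alpha$ are also $\bar F$-invariant coordinate subspaces. So the same holds for the joint eigenspaces
\[
V_{\lambda,\mu}=\ker(\alpha-\lambda)\cap\ker(\zeta-\mu)=V_\lambda\cap V^+_{\leq\lambda+\epsilon\mu}\cap V^-_{\leq\lambda-\epsilon\mu}.
\]
In particular, $\zeta=\mathrm{diag}(z)$ for some $z\in\R^{n+1}$. For $x\in V_{\lambda,\mu}$, \eqref{eq:equiv} gives $e^{sL\zeta}\bar F(x)=e^{sd\mu}\bar F(x)$. Since $\bar F$ is finite, it maps $V_{\lambda,\mu}$ onto itself, and we get $L\zeta=d\zeta$.

\step{3} {\it The points $a\pm\epsilon z$ lie in $\cP$ for small $\epsilon$.} By Step~2, $\bar F_i$ has $z$-weight $dz_i$, so $w_{a\pm\epsilon z}$ is admissible for $F$. It also follows that $\bar J$ has $z$-weight $(d-1)\sum z_i$. As $\bar J\in C$ is fixed by $T$, we get $\sum z_i=0$.

Let $Q_1,\dots,Q_s$ be forms whose classes generate $\gr_vS$ (Lemma~\ref{lem:fg}). For each $j$, either $w_a(Q_j)>v(Q_j)$, or $\ini_a(Q_j)$ lies in $C$ and has $z$-weight $0$. In both cases $w_{a\pm\epsilon z}(Q_j)\geq v(Q_j)$ for small $\epsilon$. By \eqref{eq:gen}, $w_{a\pm\epsilon z}\geq v$. This contradicts the extremality of $a$.
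\end{proof}

\sect{7. Invariant models}
We now return to $\P^n_\bfk$.

\begin{proof}[Proof of Theorem C]
Assume first that $\bfk=\C$. Let $\nu$ be totally periodic, with value group $\Z$. After replacing $f$ by an iterate, $f_*\nu=e\nu$ for some $e>0$, and $\nu$ is the only valuation with this image. The center of $\nu$ is invariant under $f$, so $\nu(Q\circ F)=e\,\nu(Q)$ for every form $Q$.

Let us check that $e=d$. The number $\tau=\sup_Q\nu(Q)/\deg Q$ is positive and finite, and the last equality gives $e\tau\leq d\tau$. Let $\ell$ be a linear form that does not vanish on the center of $\nu$, and let $Q\in S_m$. The norm of $Q/\ell^m$ under $f$ has valuation $d^n\nu(Q)/e$. It is a quotient $Q'/Q''$ of forms, where $Q'$ defines $f_*\mathrm{div}(Q)$ and has degree $d^{n-1}m$. So $\nu(Q')\geq d^n\nu(Q)/e$. This gives $\tau\geq d\tau/e$, and $e=d$.

Set $v(\sum Q_m)=\min_m(\nu(Q_m)+m)$, for $Q_m\in S_m$. This is a homogeneous divisorial valuation centered at the origin, and $F_\bullet v=v$. Choose $\varphi\in\C(\P^n)$ with $\nu(\varphi)=1$. Then $v$ is the Gauss extension of $\nu$: it is the only extension for which $\ell/\varphi$ is a unit whose residue is transcendental over the residue field of $\nu$.

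Suppose $F_\bullet v'=v$. Then $v'$ restricts to $\nu$ on $\C(\P^n)$. Moreover, $(\ell/\varphi)\circ F$ is a $v'$-unit with transcendental residue, and it is the product of $(\ell/\varphi)^d$ and a $\nu$-unit of $\C(\P^n)$. So $v'=v$. By Theorem~\ref{thm:cone}, $v$ is monomial in adapted coordinates, and so is $\nu$.

For general $\bfk$, the map $f$ and any finite set of totally periodic divisors are defined over an algebraically closed subfield that embeds in $\C$. Total periodicity, monomiality, and the existence of a basis that splits finitely many given flags are unaffected by extensions of algebraically closed fields. So any finitely many of our valuations are simultaneously monomial. Their flags therefore involve at most $2^{n+1}$ subspaces altogether, and one basis works for all of them.
\end{proof}

\begin{proof}[Proof of Corollary D]
Let $\Gamma$ be the normalization of the graph of $h$, with projections $\pi_1\colon\Gamma\to\P^n_\bfk$ and $\pi_2\colon\Gamma\to Y$. The endomorphism $f_Y$ is surjective, hence finite. So $f\times f_Y$ induces a finite surjective endomorphism $f_\Gamma$ of $\Gamma$. A prime divisor $E\subset\Gamma$ is contracted by $\pi_1$ if and only if $f_\Gamma(E)$ is. There are finitely many such divisors, so they are totally periodic, and the valuations $\ord_E$ are monomial by Theorem~C.

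Let $H$ be an ample line bundle on $Y$. Write $\pi_2^*H=\pi_1^*\mathcal O(m)(-\sum m_EE)$, the sum being over these divisors. For each $j\geq0$, the space
\begin{equation}\label{eq:sections}
H^0(\Gamma,\pi_2^*H^{\otimes j})=\{Q\in S_{jm}\,;\ \ord_E(Q)\geq jm_E\text{ for all }E\}
\end{equation}
is spanned by monomials. The direct sum of these spaces is thus a normal, finitely generated semigroup algebra. Its Proj is a toric variety, and it is the middle term of the Stein factorization of $\pi_2$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Take the coordinates of Theorem~C for $f_1$. The center of a monomial valuation is a coordinate subspace, so the totally periodic hypersurfaces are coordinate hyperplanes. Number them from $0$ to $r$.

Apply the previous proof with $Y=\P^n_\bfk$ and $H=\mathcal O(1)$. As $\pi_2$ is birational, the space \eqref{eq:sections} for $j=1$ is the linear system that defines $h$. It has a basis of monomials. So $h=g\circ h_0$, where $g$ is linear and $h_0$ is a birational monomial map.

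The divisors contracted by $\pi_2$ are also totally periodic under $f_\Gamma$. Hence $h_0$ does not contract $\{X_j=0\}$ for $j>r$, and maps it to a coordinate hyperplane. Let $e_0,\dots,e_n$ generate the rays of the fan of $\P^n$. After a permutation of the coordinates of the target, which we absorb in $g$, the matrix of $h_0$ fixes $e_j$ for all $j>r$. If $r\leq0$, it is the identity, since any $n$ of the $e_j$ form a basis. If $r\geq1$, we get the form given in Assertion~(2).
\end{proof}

The last argument also shows that $h$ is linear as soon as it contracts at most one hypersurface. In particular, {\it a polynomial automorphism of $\bbA^n_\bfk$ that conjugates two regular polynomial endomorphisms of degree $\geq2$ is affine.}

\sect{8. Normal forms}
We prove the upper bound in Theorem~B. By Theorem~A, we may assume $r\geq1$. The hyperplanes $\{X_i=0\}$, $i\leq r$, are permuted by $f_1^{-1}$. After scaling the coordinates, $f_1$ is therefore given by
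\[
F_i=X_{\sigma(i)}^d\quad(i\leq r),\qquad F_j=\sum_\alpha c_{j,\alpha}X^\alpha\quad(j>r),
\]
for some permutation $\sigma$. Since $f_1$ is a morphism, each $F_j$, $j>r$, contains a monomial $X^{\beta_j}$ in the variables $X_{r+1},\dots,X_n$ only. The map $h_0$ is a change of variables $X\mapsto X'$ with $X^\gamma=(X')^{M\gamma}$, where $M\in\GL_{n+1}(\Z)$ preserves the sum of the coordinates and each of the last $n-r$ coordinates.

\begin{lem}\label{lem:normal}
If $f'=h_0\circ f_1\circ h_0^{-1}$ is an endomorphism, there is a permutation $\sigma'$ such that $f'$ is given by the polynomials
\[
F'_i=X_{\sigma'(i)}^d\quad(i\leq r),\qquad F'_j=\sum_\alpha c_{j,\alpha}X^{\beta_j+M(\alpha-\beta_j)}\quad(j>r).
\]
\end{lem}

\begin{proof}
The map $h_0$ is an automorphism of $U=\{X_0\cdots X_r\neq0\}$, and $f_1\colon U\to U$ is finite. So $f'\colon U\to U$ is finite, and $f'^{-1}(U)=U$. Hence each $F'_i$, $i\leq r$, is a multiple of some $X^d_{\sigma'(i)}$. The ratios $F'_i/F'_0$ are Laurent monomials with coefficient $1$, so all these multiples may be taken equal to $1$.

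For $j>r$, the conjugacy equation then shows that $F'_j(X')$ is the product of $F_j(X)$ and a Laurent monomial in $X_0,\dots,X_r$ with coefficient $1$. The term coming from $X^{\beta_j}$ has the same exponents in the last $n-r$ variables, and total degree $d$. So it is a multiple of $(X')^{\beta_j}$, and this determines the other terms.
\end{proof}

\begin{rem}
When $\sigma$ is the identity, which holds for an iterate of $f_1$, we get a complete list of the conjugacies. Let $(\varepsilon_j)$ be the standard basis of $\Z^{n+1}$. For any $M$ as above, $f'$ is given by $F'_i=X_i^d$ and $F'_j=\sum c_{j,\alpha}X^{d\varepsilon_j+M(\alpha-d\varepsilon_j)}$. It is an endomorphism if and only if all these exponents are non-negative, for in that case $F'$ and $F$ agree on $X_0=\dots=X_r=0$.
\end{rem}

Let $\Sigma$ be the set of vectors $\alpha-\beta_j$ with $c_{j,\alpha}\neq0$, and let $\rho\leq n$ be its rank. By Lemma~\ref{lem:normal}, $f'$ is determined by $\sigma'$ and by the images under $M$ of $\rho$ independent vectors $\gamma_l\in\Sigma$. The first $r+1$ coordinates of $M\gamma_l$ lie in $\{0,\dots,d\}$. Their sum, and the other coordinates, do not depend on $M$. So
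\begin{equation}\label{eq:count}
\text{there are at most }(r+1)!\,(d+1)^{r\rho}\text{ possibilities for }f'.
\end{equation}
If $r=n$, then $\rho=0$. Hence $r\rho\leq(n-1)^2$, unless $r=n-1$ and $\rho=n$.

In that last case, form the $n\times n$ matrix whose $l$-th column consists of the first $n$ coordinates of $M\gamma_l$. Its rows $a_0,\dots,a_{n-1}$ are non-negative and independent. Their sum $s\in\{1,\dots,d\}^n$ and the lattice they generate do not depend on $M$. Permuting the rows amounts to a linear conjugacy of $f'$. So we may assume that the Euclidean norm of $s\wedge a_2\wedge\dots\wedge a_{n-1}$ is maximal among the products of $s$ with $n-2$ rows.

There are at most $(d+1)^{n(n-2)}$ choices for $(a_2,\dots,a_{n-1})$; fix one. Since $(s,a_1,\dots,a_{n-1})$ is a basis of the lattice, two possible values $a_1$ and $a_1'$ of the row of index $1$ satisfy
\[
a_1'=\pm a_1+m_0s+\sum_{i\geq2}m_ia_i,\qquad m_i\in\Z.
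\]
Take the exterior product with $s$ and with the $a_l$ for $l\geq2$, $l\neq i$. The maximality gives $|m_i|\leq2$ for $i\geq2$. All rows lie between $0$ and $s$, so $|m_0|\leq2n$. The number of choices for $a_1$ is thus bounded in terms of $n$, and $a_0$ is determined by the other rows. We get $O(d^{n(n-2)})$ linear classes in this case, and the upper bound is proved.

\sect{9. Centralizers}
The centralizer in $\PGL_{n+1}(\bfk)$ of an endomorphism of degree $\geq2$ is finite \cite[\S7]{CX}. With Theorem~A, this gives the following description of its centralizer in the Cremona group.

\begin{cor}
Let $f$ be an endomorphism of $\P^n_\bfk$ of degree $\geq2$. In the coordinates of Theorem~A, the monomial maps that commute with $f$ form a subgroup of finite index in the centralizer of $f$ in $\Bir(\P^n_\bfk)$. If $f$ has at most one totally periodic hyperplane, this centralizer is a finite subgroup of $\PGL_{n+1}(\bfk)$.
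\end{cor}

\begin{proof}
The second assertion follows from Theorem~A(1), so assume $r\geq1$. If $h=g\circ h_0$ commutes with $f$, then $g^{-1}\circ f\circ g=h_0\circ f\circ h_0^{-1}$ belongs to a finite set, by \eqref{eq:count}. So $g$ belongs to a finite set. Two elements of the centralizer with the same $g$ differ by a monomial map.
\end{proof}

\sect{10. Large birational classes}
Example~\ref{eg} gives $\kappa(n,d)\geq2$ for $n\geq3$. It remains to prove the lower bound of Theorem~B when $d$ is large.

Let $D$ be an $n\times(n-1)$ matrix with integer entries in $[1,d/n]$. Denote its columns by $\alpha_1,\dots,\alpha_{n-1}$, and the sum of the entries of $\alpha_l$ by $s_l$. With $x=(x_0,\dots,x_{n-1})$, define an endomorphism of $\P^n_\bfk$ by
\[
f_D[x:y]=\Big[x_0^d:\dots:x_{n-1}^d:\ y^d+\sum_{l=1}^{n-1}x^{\alpha_l}y^{d-s_l}\Big].
\]
Let $\Delta_0$ and $\Delta_1$ be the minors of $D$ obtained by deleting the first and the second row. Say that $D$ is {\bf good} if $s_1\Delta_0$ and $s_2\Delta_1$ are coprime integers.

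We use the following theorem of Poonen \cite[Theorem 3.1]{Poonen}. If two integer polynomials in $N$ variables are coprime over $\Q$, the proportion of points of $\{1,\dots,B\}^N$ at which their values are coprime tends to $\prod_p(1-n_p/p^N)$, where $n_p$ is the number of their common zeros modulo $p$. Here the two polynomials are coprime because $n\geq3$, so $n_p=O(p^{N-2})$. No factor vanishes, since $s_1\Delta_0$ takes the value $1$ on some integer matrix. So the limit is positive, and there are at least $c\,d^{n(n-1)}$ good matrices, for some $c>0$ depending on $n$. At least $c\,d^{(n-1)^2}$ of them have the same column sums.

{\it If $D$ and $D'$ are good and have the same column sums, then $f_D$ and $f_{D'}$ are birationally conjugate.} Indeed, the maximal minors of $D$ are coprime, so its columns can be completed to a basis of $\Z^n$. Since $s_1$ and $s_2$ are coprime, the added vector may be chosen with sum $0$. The same holds for $D'$. So some $M\in\GL_n(\Z)$ preserves the sum of the coordinates and satisfies $MD=D'$. The change of variables $x^\gamma=(x')^{M\gamma}$, $y'=y$ conjugates $f_D$ to $f_{D'}$.

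{\it If $f_D$ and $f_{D'}$ are linearly conjugate, then $D$ and $D'$ differ by permutations of rows and columns.} Indeed, $s_l\geq2$, so the last component of $f_D$ has no term of degree $d-1$ in $y$, and it is not equal to $y^d$. It follows that the only totally invariant hyperplanes are the $\{x_i=0\}$. A linear conjugacy thus permutes the $x_i$ up to scalars, and sends $y$ to $\lambda y+\ell(x)$. Comparing the terms of degree $d-1$ in $y$ gives $\ell=0$. Comparing the remaining monomials gives the assertion.

Altogether $\kappa(n,d)\geq c\,d^{(n-1)^2}/(n!\,(n-1)!)$ for large $d$, and the proof of Theorem~B is complete.

\begin{thebibliography}{99}

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, Existence of minimal models for varieties of log general type, \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem{Blanc} J. Blanc, Conjugacy classes of affine automorphisms of $\mathbb K^n$ and linear automorphisms of $\P^n$ in the Cremona groups, \emph{Manuscripta Math.} 119 (2006).

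\bibitem{Blum} H. Blum, Existence of valuations with smallest normalized volume, \emph{Compos. Math.} 154 (2018).

\bibitem{Braun} L. Braun, The local fundamental group of a Kawamata log terminal singularity is finite, \emph{Invent. Math.} 226 (2021).

\bibitem{CX} S. Cantat, J. Xie, Birational conjugacies between endomorphisms on the projective plane, arXiv:2006.00051.

\bibitem{DJ} M. Dabija, M. Jonsson, Endomorphisms of the plane preserving a pencil of curves, \emph{Internat. J. Math.} 19 (2008).

\bibitem{FJ} C. Favre, M. Jonsson, Dynamical compactifications of $\C^2$, \emph{Ann. of Math.} 173 (2011).

\bibitem{HMX} C. Hacon, J. McKernan, C. Xu, ACC for log canonical thresholds, \emph{Ann. of Math.} 180 (2014).

\bibitem{JM} M. Jonsson, M. Musta\c{t}\u{a}, Valuations and asymptotic invariants for sequences of ideals, \emph{Ann. Inst. Fourier} 62 (2012).

\bibitem{KT} T. Kawakami, B. Totaro, Endomorphisms of varieties and Bott vanishing, \emph{J. Algebraic Geom.} 34 (2025).

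\bibitem{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{Li} C. Li, Minimizing normalized volumes of valuations, \emph{Math. Z.} 289 (2018).

\bibitem{LX1} C. Li, C. Xu, Stability of valuations: higher rational rank, \emph{Peking Math. J.} 1 (2018).

\bibitem{LX2} C. Li, C. Xu, Stability of valuations and Koll\'ar components, \emph{J. Eur. Math. Soc.} 22 (2020).

\bibitem{LM2} Y. Luo, S. Meng, Log Calabi--Yau structure for endomorphisms on $\mathbf P^n$, arXiv:2608.02114.

\bibitem{LM} Y. Luo, S. Meng, Totally invariant subvarieties of $\mathbf P^n$, arXiv:2610.10103.

\bibitem{MY} Y. Matsuzawa, S. Yoshikawa, Totally invariant subsets of endomorphisms of projective space, arXiv:2611.36041.

\bibitem{Poonen} B. Poonen, Squarefree values of multivariable polynomials, \emph{Duke Math. J.} 118 (2003).

\bibitem{Xu} C. Xu, A minimizing valuation is quasi-monomial, \emph{Ann. of Math.} 191 (2020).

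\bibitem{XZ1} C. Xu, Z. Zhuang, Uniqueness of the minimizer of the normalized volume function, \emph{Camb. J. Math.} 9 (2021).

\bibitem{XZ2} C. Xu, Z. Zhuang, Stable degenerations of singularities, \emph{J. Amer. Math. Soc.} 38 (2025).

\bibitem{Yo} S. Yoshikawa, Construction of log Calabi--Yau boundaries from int-amplified endomorphisms, arXiv:2610.09437.

\end{thebibliography}

\end{document}
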